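# Four-point patterns and the multidimensional Szemerédi theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a subset of $[N]^3$ of density $\delta$ contains a three-dimensional corner once $N$ exceeds a tower of exponentials of fixed height with $1/\delta$ at the top. A bound of the same kind follows for every four-point pattern in every dimension, including the axis-parallel square. For these patterns, hypergraph regularity gives a bound in which the tower function is itself iterated.

## §1. Introduction.

Let $X$ be a finite subset of $\mathbb Z^k$. Furstenberg and Katznelson [FK] proved that if $N$ is large enough, then every subset of $[N]^k$ of density $\delta$ contains a set $a+dX$ with $d>0$. The first explicit bounds for $N$ came from hypergraph regularity, in the work of Gowers [G2, Theorem 10.3] and of Nagle, Rödl, Schacht and Skokan [NRS, RS]. They climb one level of the Ackermann hierarchy for each point added to $X$. When $|X|=4$, a case treated earlier through [FR] and [So], they are of wowzer type. Moshkovitz and Shapira [MS] showed that such growth is unavoidable in the regularity lemma itself.

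Gowers has asked for *reasonable* bounds, meaning towers of fixed height, and he proved them in one dimension [G1]. For $|X|=3$ they are due to Shkredov [Shk], and Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] have since obtained a quasipolynomial bound. For four points, Peluse [Pe] has a reasonable bound for L-shapes over finite fields, and [JLLOS] contains one for the *colouring* problem for three-dimensional corners. A recent preprint of Shelah [She] states a primitive recursive bound for the density Hales–Jewett theorem, and hence for all $X$, two levels of the Grzegorczyk hierarchy above the towers of fixed height. See [SW] for a recent account. As far as we know, no reasonable density bound has been found for squares or for three-dimensional corners. We shall prove one.

Throughout, a *corner* is a set $\{p,p+de_1,p+de_2,p+de_3\}\subset\mathbb Z^3$ with $d\ne0$. We call $p$ its *apex* and the other three points its *base*. We write $\exp_K$ for the $K$-fold iterated exponential.

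**Theorem 1.1.** *There is an absolute constant $K$ such that if $0<\delta\le1$ and $N\ge\exp_K(1/\delta)$, then every subset of $[N]^3$ of size at least $\delta N^3$ contains a corner with $d>0$.*

**Corollary 1.2.** *There is an absolute constant $K$ with the following property. Let $X\subset\mathbb Z^k$ have four points and $\ell_\infty$-diameter $\Delta$. If $N\ge k\Delta\exp_K(1/\delta)$, then every subset of $[N]^k$ of size at least $\delta N^k$ contains a set $a+dX$ with $d>0$.*

In particular, a subset of $[N]^2$ with no axis-parallel square has size $O(N^2/\log\cdots\log N)$, with a fixed number of logarithms. We obtain nothing new for patterns of five or more points, or for the removal lemma.

Several ingredients are borrowed. The density increment comes from a region that the set must avoid, as in Ajtai and Szemerédi [AS] and Polymath [Po]. Working inside sets of one variable that have been made uniform is Shkredov's idea, which Peluse extended to higher uniformity norms. Our use of linear forms follows Green and Tao [GT], and the regularity lemma of §5 is a relative of those in [DLR] and [FrK]. In §7 we translate a whole random sample by a common amount, as Croot and Sisask do [CS]. The main new ingredient is Lemma 4.1, together with its use to control the distribution of the apex. The only deep result we quote is Gowers's local inverse theorem.

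## §2. A discussion of the method.

This section is motivation only, and nothing later depends on it.

Let $A$ be a corner-free set of density $\delta$. Given $p=(x,y,z)$ and an integer $w$, put
$$p_j=p+(w-x-y-z)e_j\qquad(j=1,2,3).\tag{1}$$
The set $V_j=\{p:p_j\in A\}$ is invariant under translation by $e_j$. An intersection of three sets with these three invariances is called a *cylinder intersection*. Apart from one plane, $A$ is disjoint from $V_1\cap V_2\cap V_3$. If that set is large, then $A$ has increased density on its complement, and hence on some cylinder intersection $\Sigma$.

To repeat the argument we need many corners with base in $\Sigma$. Their apexes automatically lie in $\Sigma$, but they might all lie in a small part of it that $A$ avoids. The known remedies, which are to regularize $\Sigma$ or to cut it into grids, are too expensive to iterate.

Our remedy is to replace points by $m\times m\times m$ arrays. To see why this helps, let $\mathbf x,\mathbf y,\mathbf z$ be random $m$-tuples whose joint law is invariant under permuting each tuple. Suppose that any two of them consist of $2m$ independent uniform variables. Superadditivity of mutual information gives
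$$I(\mathbf x;\mathbf y,\mathbf z)\ge mI(x_1;\mathbf y,\mathbf z)=mI(\mathbf y;x_1,\mathbf z)\ge m^2I(y_1;x_1,\mathbf z)=m^2I(\mathbf z;x_1,y_1)\ge m^3I(z_1;x_1,y_1).$$
So biasing one point, without biasing any pair of tuples, costs entropy of order $m^3$. Forcing the whole array into a cylinder intersection imposes only $3m^2$ constraints.

To exploit this gap, we must place the base of a corner in a given set of density $\alpha$ at a cost that is *linear* in $\log(1/\alpha)$. This becomes possible after restricting the six quantities $x,y,z,x+y,x+z,y+z$ to suitable sets. Those sets are very sparse, but they can be made uniform, and then their densities never affect the choice of $m$. That separation is what keeps the height of the tower bounded.

## §3. Definitions and standard tools.

### 3.1. Elementary bounds.

We write $\mathcal E(t_1,\dots,t_k)$ for a quantity bounded by $\exp_j(t_1+\dots+t_k)$ with $j$ absolute, and call it *elementary* in the $t_i$. Compositions of elementary bounds are elementary. Also, if $x_0,F,R$ are elementary and $x_{i+1}\le(2x_i)^F$, then $x_R$ is elementary. All our iterations will be of this kind.

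In an argument with a uniformity parameter $\gamma$, we write $o(1)$ for a quantity of modulus at most $F\gamma^{1/F}$. Here $F$ is elementary in the other parameters, which never include the size of the ambient grid or group. Thus $o(1)$ can be made smaller than any inverse elementary quantity while $1/\gamma$ stays elementary. For functions, $o(1)$ refers to the mean of the modulus.

### 3.2. Decompositions of measures.

Let $\mu_C$ denote the uniform probability measure on a finite set $C$. Distances between measures are $\ell_1$-distances. An *$\eta$-decomposition* of a probability measure $\mu$ is a finite family of probability measures $\mu_j$, with weights $w_j\ge0$, such that $\sum w_j\mu_j$ is within $\eta$ of $\mu$. Its *spread* at a set $S$ is $\sum w_j|\mu_j(S)-\mu(S)|$.

**Lemma 3.1.** *Let $S_1,\dots,S_r$ be sets, let $0<\epsilon\le1/2$, let $R=\lceil10r/\epsilon^3\rceil$ and let $\eta\le\epsilon/2R$. Start with $\mu$. In each round, let every unfinished measure either be declared finished or be replaced by an $\eta$-decomposition with spread at least $\epsilon$ at some $S_i$. Then within $R$ rounds the finished measures form a $2\epsilon$-decomposition of $\mu$.*

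**Proof.** During $R$ rounds the total weight is at most $(1+\eta)^R\le2$, and the accumulated error is at most $2R\eta\le\epsilon$. Every $\eta$-decomposition of a measure $\sigma$ satisfies
$$\sum w_j\sigma_j(S)^2\ge\sigma(S)^2+\sum w_j(\sigma_j(S)-\sigma(S))^2-3\eta.$$
So, by Cauchy–Schwarz, a replacement increases the weighted sum of $\sum_i\sigma(S_i)^2$ by at least $\epsilon^2/2-3r\eta\ge\epsilon^2/4$ times the weight replaced. This sum never exceeds $2r$. Hence in some round the weight replaced is at most $\epsilon$. $\square$

### 3.3. Uniformity norms.

Let $G=\mathbb Z_N$, with $N$ an odd prime. For $f:G\to\mathbb R$ and $k\in G^s$, put $\Delta_kf(x)=\prod_{e\in\{0,1\}^s}f(x+e\cdot k)$. The uniformity norms increase with $s$ and satisfy
$$\|f\|_{U^s}^{2^s}=\mathbb E_k\mathbb E_x\Delta_kf(x),\qquad\|f\|_{U^{s+1}}^{2^{s+1}}=\mathbb E_k(\mathbb E_x\Delta_kf(x))^2.$$
Fourier expansion gives
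$$|\mathbb E_{x,y}f(x)g(y)c(x+y)|\le\|f\|_2\|g\|_2\|c\|_{U^2}.\tag{2}$$

Call a list of non-zero linear forms $\psi_1,\dots,\psi_t$ *admissible* if their coefficients lie in $\{0,\pm1\}$ and no two agree up to sign. For such a list, the generalized von Neumann inequality (see [GT] and [GW, Theorem 2.3]) says that $|\mathbb E\prod f_i(\psi_i)|\le\min_i\|f_i\|_{U^t}$ whenever all $|f_i|\le1$.

**Lemma 3.2.** *Let $H\ge1$ and $s\ge2$, and let $f_1,\dots,f_t:G\to[0,H]$ satisfy $\|f_i-1\|_{U^s}\le\gamma$.*

(i) *Let $\psi_i(u,v)$ be an admissible list of forms in two groups of variables, each form involving a variable from $v$. If $s\ge2t$, then*
$$\mathbb E_u\Big|\mathbb E_v\prod_if_i(\psi_i(u,v))-1\Big|^2\le4tH^{2t}\gamma.$$

(ii) *If $h_1=0$ and $h_2,\dots,h_t$ are independent and uniform, then for any signs*
$$\mathbb E_h\Big\|\prod_if_i(\pm x+h_i)-1\Big\|_{U^{s-1}}\le tH^t\gamma.$$

**Proof.** For (i), expand the square. The $2t$ forms $\psi_i(u,v)$, $\psi_i(u,v')$ are admissible, so we may replace the factors by 1 one at a time.

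For (ii), translation invariance lets us make $h_1$ uniform as well. Telescope the difference into $t$ products, each containing a factor $g=f_i-1$. The expected $2^{s-1}$th power of the norm of such a product is at most $H^{t2^{s-1}}\mathbb E_{k\in G^{s-1}}|\mathbb E_x\Delta_kg(x)|$. By Cauchy–Schwarz this is at most $(H^t\gamma)^{2^{s-1}}$. $\square$

We use [G1, Theorem 18.1] in the following form.

**Theorem 3.3.** *For $s\ge2$ and $\gamma>0$ there is $F=\mathcal E(s,1/\gamma)$ with the following property. Let $N\ge F$ be prime and let $f:\mathbb Z_N\to[-1,1]$ satisfy $\|f\|_{U^s}\ge\gamma$. Then $[N]$ can be partitioned into at most $N^{1-1/F}$ arithmetic progressions $P$ with $\sum_P|\sum_{x\in P}f(x)|\ge N/F$.*

The statement in [G1] has explicit elementary constants, but concerns balanced functions of sets and progressions mod $N$. The passage to the form above is routine. If $|\mathbb Ef|$ is not small, use the trivial partition. Otherwise, choose a random set containing each $x$ with probability $(1+f(x))/2$. With high probability its balanced function differs from $(f-\mathbb Ef)/2$ by a function with negligible $U^s$ norm and with sum $O(\sqrt{|P|\log N})$ on every progression $P$. Finally, by Dirichlet's theorem, a progression mod $N$ of length $l$ splits into $O(\sqrt l)$ integer progressions.

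### 3.4. Split functions and cells.

Let $\ell$ range over the six forms
$$x,\quad y,\quad z,\quad x+y,\quad x+z,\quad y+z.$$
A function on $\mathbb Z^3$ or $G^3$ is *split* if it has the form $\prod_\ell u_\ell(\ell(p))$ with $0\le u_\ell\le1$. A *split set* is a set $\{p:\ell(p)\in U_\ell\text{ for all }\ell\}$. Each of the six forms omits a variable, so a split set is a cylinder intersection.

Let $\mathcal K(H)$ consist of the non-negative combinations of split functions whose coefficients sum to at most $H$. By taking level sets, we may always assume that these split functions are indicators. Products of split functions are split. If $u$ is split, then $1-u\in\mathcal K(6)$ by telescoping.

A *cube* of size $n$ is a set $v+q[n]^3$ with $q$ a positive integer. A *cell* $C$ is a non-empty intersection of a cube with a split set, both regarded as part of the data. Its *size* is $n$ and its *density* is $\beta_C=|C|/n^3$. The maps $p\mapsto v+qp$ respect all our notions, so when discussing a cell we may take its cube to be $[n]^3$.

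Having done so, let $N$ be the least prime exceeding $5n$, so that $N\le10n$. Let $\beta_\ell\ge\beta_C$ be the proportion of $p\in[n]^3$ with $\ell(p)\in U_\ell$. Define $\nu_\ell$ on $G=\mathbb Z_N$ to be $1_{U_\ell}/\beta_\ell$ on the interval $I_\ell=\ell([n]^3)$, and 1 elsewhere. The cell is *$(s,\gamma)$-uniform* if $\|\nu_\ell-1\|_{U^s}\le\gamma$ for every $\ell$.

Put $\nu(p)=\prod_\ell\nu_\ell(\ell(p))$. On $[n]^3$ this equals $\nu_01_C$ for a constant $\nu_0\ge1$. For a uniform cell, three applications of (2) give
$$\nu_0|C|/N^3=(n/N)^3+o(1).\tag{3}$$

Finally, $C$ is *$(\epsilon,M)$-regular* for a set $S$ if
$$|\mathbb E_{p\in C}(1_S(p)-\mu_C(S))g(p)|\le\epsilon$$
whenever $g,g'\in\mathcal K((2/\beta_C)^M)$ satisfy $\mathbb E_{p\in C}|g(p)+g'(p)-1|\le\epsilon^5$.

## §4. The main lemma: averages over arrays.

Let $k$ be 2 or 3. Let $X_1,\dots,X_k$ be finite sets with non-negative weights on their elements, and let $\omega$ be a non-negative function on their product. An *array of type $j$* is an element of
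$$X_1^m\times\dots\times X_j^m\times X_{j+1}\times\dots\times X_k.$$
It has $k$ *blocks*, and it has $m^j$ *points*, obtained by selecting one entry from each block. Its weight is the product of the weights of its entries and the values of $\omega$ at its points. We assume that these weights are not all zero, and let $\sigma_j$ be the probability measure proportional to them.

An *array* means an array of type $k$. The system is *$\eta$-consistent* if, for every $j$, the marginal of $\sigma_k$ obtained by keeping one entry from each of the last $k-j$ blocks is within $\eta$ of $\sigma_j$. By symmetry it does not matter which entries are kept. Given a function $\phi$ of points, let $\bar\phi$ be its average over the points of an array.

**Lemma 4.1.** *Suppose that the system is $\eta$-consistent and that $0\le\phi\le1$. Then $\bar\phi=\phi_1+\dots+\phi_k+Z$, where*

(i) *$\phi_j$ does not depend on the $j$th block, $|\phi_j|\le2^{j-1}$, and $|Z|\le8$;*

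(ii) $\mathbb E_{\sigma_k}(\phi_1+\dots+\phi_k)\le\mathbb E_{\sigma_0}\phi+8\eta$;

(iii) $\sigma_k(Z>\eta)\le\exp(-\eta^2m^k)$.

**Proof.** We define functions $Z_j$ on arrays of type $j$, starting with $Z_0=\phi$. Given $Z_{j-1}$, put
$$\psi_j=\frac1{\eta m^{j-1}}\log\mathbb E_{\sigma_{j-1}}\big[\exp(\eta m^{j-1}Z_{j-1})\ \big|\ \text{all blocks but the }j\text{th}\big],$$
with $\psi_j=0$ where the condition has probability zero. Let $Z_j$ be the average of $Z_{j-1}-\psi_j$ over the $m$ entries of the $j$th block. By induction $|\psi_j|\le2^{j-1}$ and $|Z_j|\le2^j$. Let $\phi_j$ be the average of $\psi_j$ over the choices of one entry from each of blocks $j+1,\dots,k$, and let $Z=Z_k$. This gives the required identity and (i).

Under $\sigma_j$, conditionally on the other blocks, the $m$ entries of block $j$ are independent. Each has the conditional law that the single entry has under $\sigma_{j-1}$. Therefore $\exp(\eta m^jZ_j)$ is a product of $m$ conditionally independent variables of conditional mean 1, and
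$$\mathbb E_{\sigma_j}\exp(\eta m^jZ_j)=1\qquad(1\le j\le k).$$
Markov's inequality now gives (iii). By Jensen's inequality,
$$\mathbb E_{\sigma_{j-1}}\psi_j\le\frac1{\eta m^{j-1}}\log\mathbb E_{\sigma_{j-1}}\exp(\eta m^{j-1}Z_{j-1}).$$
The right-hand side is zero when $j\ge2$. When $j=1$ it is at most $\mathbb E_{\sigma_0}\phi+\eta/8$, by Hoeffding's lemma. Consistency gives $\mathbb E_{\sigma_k}\phi_j\le\mathbb E_{\sigma_{j-1}}\psi_j+2^{j-1}\eta$, and (ii) follows. $\square$

In both our applications, the weight of an array of any type is proportional to a product of vertex weights and edge weights over the complete $k$-partite graph on its entries. For any $k$-partite graph $\Gamma$, let $t(\Gamma)$ be the mean of the corresponding product when each vertex is mapped uniformly into its set $X_i$.

**Lemma 4.2.** *Suppose that there are positive constants, one for each class and one for each pair of classes, with the following property. Whenever $\Gamma$ has at most $2m$ vertices in each class, $t(\Gamma)$ is within a factor $1\pm\theta$ of the product of the constants over its vertices and edges. Then the system is $O(\sqrt\theta)$-consistent.*

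**Proof.** Given an array of type $j$, let $f$ be the mean of the additional weight over its extensions to type $k$, divided by the product of the additional constants. Apply the hypothesis to the graph of type $j$, to the graph of type $k$, and to two copies of the latter glued along the former. It shows that $\mathbb E_{\sigma_j}f$ and $\mathbb E_{\sigma_j}f^2$ are $1+O(\theta)$. The marginal of $\sigma_k$ has density $f/\mathbb E_{\sigma_j}f$ with respect to $\sigma_j$, so Cauchy–Schwarz finishes the proof. $\square$

## §5. A regularity lemma for cells.

We first show that uniformity can be obtained at a cost in density that does not depend on how much uniformity is wanted.

**Lemma 5.1.** *Let $C$ be a cell of size $n$ and density at least $\beta$, let $s\ge2$ and let $0<\gamma,\eta\le1/2$. There is $F=\mathcal E(s,1/\gamma,1/\eta,1/\beta)$ such that if $n\ge F$, then $\mu_C$ has an $\eta$-decomposition into measures $\mu_D$, where each $D\subset C$ is an $(s,\gamma)$-uniform cell of size at least $n^{1/F}$ and density at least $\eta\beta/3$.*

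**Proof.** Keep the sets $U_\ell$ fixed. Call a cube *bad* if, after it is rescaled and its own $\beta_\ell$ are computed, some $f=(1_{U_\ell}-\beta_\ell)1_{I_\ell}$ has $U^s$ norm greater than $\gamma\eta\beta/3$. If $Q$ is not bad and $C\cap Q$ has density at least $\eta\beta/3$, then $C\cap Q$ is $(s,\gamma)$-uniform, because $\nu_\ell-1=f/\beta_\ell$.

Consider a bad cube, rescaled to $[n]^3$. Theorem 3.3 gives $c\le1$, with $1/c$ elementary, and a partition of $I_\ell$ into $O(n^{1-c})$ progressions $P$ with $\sum_P|\sum_{t\in P}f(t)|\ge cn$. Refine it, multiplying the number of progressions by $O(c^{-2})$, so that each has diameter at most $c^2n/100$.

Let $r(t)$ be the number of $p\in[n]^3$ with $\ell(p)=t$. It varies by at most $c^2n^2/100$ on each $P$. The progressions that meet the first or last $cn/8$ points of $I_\ell$ contain at most $cn/2$ points, and on all the others $r\ge cn^2/8$. Hence
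$$\sum_P\Big|\sum_{p:\,\ell(p)\in P}f(\ell(p))\Big|\ge\frac{c^2n^3}{16}-\frac{c^2n^3}{50}\ge\frac{c^2n^3}{25}.$$

Let $P$ have length at least $n^{c/2}$, so that its common difference $q$ is at most $4n^{1-c/2}$. Tile $\mathbb Z^3$ by cubes of difference $q$ and size $l=\lfloor n^{c/4}\rfloor$, and keep those contained in the slab $\{p\in[n]^3:\ell(p)\in P\}$. A point of the slab is missed only if it is within $ql$ of the boundary of $[n]^3$, or $\ell(p)$ is among the first or last $2l$ terms of $P$. These points, together with the slabs of the shorter progressions, number $O(c^{-2}n^{3-c/4})$ in all.

We have therefore found an $O(c^{-2}n^{-c/4})$-decomposition of the bad cube into disjoint cubes of size $l$. For elementarily large $n$, its spread at $\ell^{-1}(U_\ell)$ is at least $c^2/30$.

Apply Lemma 3.1 to these six sets with $\epsilon=\min(c^2/30,\eta\beta/6)$. We obtain disjoint cubes, none bad, of size at least $n^{(c/5)^R}$, covering all but a proportion $\eta\beta/3$ of the original cube. Discard those in which $C$ has density less than $\eta\beta/3$. At most $2\eta|C|/3$ points of $C$ have been lost. $\square$

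**Theorem 5.2.** *Let $0<\epsilon\le10^{-5}$ and $M\ge1$. There is $J=\mathcal E(1/\epsilon,M)$ such that for all $\beta,s,\gamma$ there is $F=\mathcal E(1/\epsilon,M,1/\beta,s,1/\gamma)$ with the following property. Let $C$ be a cell of size $n\ge F$ and density at least $\beta$, and let $S_1,S_2,S_3$ be sets. Then $\mu_C$ has an $\epsilon$-decomposition into measures $\mu_D$, where each $D\subset C$ is a cell of size at least $n^{1/F}$ and density at least $(\beta/2)^J$ that is $(s,\gamma)$-uniform and $(\epsilon,M)$-regular for every $S_i$.*

**Proof.** Begin by applying Lemma 5.1 with $\eta=\epsilon^5$. Declare a uniform cell $D$ finished if it is regular for all three sets.

Otherwise, let $g,g'\in\mathcal K(H)$ witness its irregularity for $S_i$, where $H=(2/\beta_D)^M$. Write $g$ and $g'$ as combinations of indicators of split sets, so that $g+g'=\sum\lambda_j1_{V_j}$ with $\sum\lambda_j\le2H$. The measures $\mu_{D\cap V_j}$, with weights $\lambda_j\mu_D(V_j)$, form an $\epsilon^5$-decomposition of $\mu_D$. The terms coming from $g$ show that its spread at $S_i$ is at least $\epsilon$.

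Discard the terms with $\mu_D(V_j)<\epsilon^5/H$, which have total weight at most $2\epsilon^5$. Apply Lemma 5.1 with $\eta=\epsilon^5$ to the rest. The result is a $5\epsilon^5$-decomposition into uniform cells of density at least $\epsilon^{10}\beta_D/3H$, with spread at least $\epsilon/4$.

Lemma 3.1, with parameter $\epsilon/4$, stops this process after $O(\epsilon^{-3})$ rounds, and the total error is at most $\epsilon$. Each round multiplies $\log(2/\beta_D)$ by $O(M+\log(1/\epsilon))$, which gives $J$. The bound on the sizes follows from Lemma 5.1. $\square$

Since $J$ does not depend on $\gamma$, we may choose $\gamma$ to be small in terms of the density of the cells that the theorem produces. We shall always do so.

## §6. A counting lemma for arrays.

For $\Sigma\subset\mathbb Z^3$, let $\mathcal A(\Sigma)$ be the set of arrays all of whose $m^3$ points lie in $\Sigma$. With unit vertex weights and $\omega=1_\Sigma$, the measure $\sigma_0$ is $\mu_\Sigma$ and $\sigma_3$ is uniform on $\mathcal A(\Sigma)$.

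**Lemma 6.1.** *Given $m$ and $\rho,\eta>0$, there is $\epsilon_0\ge1/\mathcal E(m,1/\rho,1/\eta)$ such that the following holds for $\epsilon\le\epsilon_0$. Let $W=W_1\cap W_2\cap W_3$, where $W_j$ is invariant under $e_j$. Let $C$ be a cell with $\mu_C(W)\ge\rho$ that is $(\epsilon,18m^2)$-regular for each $W_j$ and $(36m^2,\gamma)$-uniform, where $1/\gamma$ exceeds a suitable $\mathcal E(m,1/\rho,1/\eta,1/\epsilon,1/\beta_C)$. Then the system defined by $\Sigma=C\cap W$ is $\eta$-consistent, and*
$$|\mathcal A(\Sigma)|\ge\tfrac12\rho^{3m^2}|\mathcal A(C)|.$$

**Proof.** Work in $G$. Give a vertex $x$ of the first class the weight $1_{[n]}(x)\nu_x(x)$, give an edge $xy$ the weight $\nu_{x+y}(x+y)1_{W_3}(x,y)$, and treat the other classes similarly. On $[n]$ these weights are constant multiples of indicators, so they define the correct measures $\sigma_j$.

Put $\rho_j=\mu_C(W_j)\ge\rho$, and let $\Gamma$ have at most $2m$ vertices in each class. We shall replace the factors $1_{W_j}$ in $t(\Gamma)$ by $\rho_j$, one at a time.

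Suppose that the next factor belongs to an edge $xy$. Let $g(x,y)$ be the average, over the other vertices, of the product of all current weights except those of $x$, $y$ and $xy$. When the other vertices are fixed, this product is a split function times a product of at most $18m^2$ factors $\nu_\ell$. Replace that split function $u$ by $1-u$, and call the resulting average $g'$. Then $g,g'\in\mathcal K((2/\beta_C)^{18m^2})$, and $g+g'=1+o(1)$ by Lemma 3.2(i). Regularity and (3) give
$$\big|\mathbb E_{p\in G^3}1_{[n]^3}(p)\nu(p)(1_{W_3}(x,y)-\rho_3)g(x,y)\big|\le\epsilon.$$
By (2) and a second moment calculation,
$$\mathbb E_z1_{[n]}(z)\nu_z(z)\nu_{x+z}(x+z)\nu_{y+z}(y+z)=n/N+o(1)$$
as a function of $(x,y)$. So the replacement changes $t(\Gamma)$ by at most $10\epsilon+o(1)$.

When all these replacements have been made, (2) lets us replace each remaining edge factor $\nu_\ell$ by 1. Thus, if $\Gamma$ has $v$ vertices and $m_j$ edges avoiding class $j$, then
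$$t(\Gamma)=(n/N)^v\rho_1^{m_1}\rho_2^{m_2}\rho_3^{m_3}+O(m^2\epsilon)+o(1).$$
Lemma 4.2 gives consistency. Comparing with the same formula for $W=\mathbb Z^3$ gives the inequality. $\square$

## §7. Finding the base of a corner.

For a triple $T=(a,b,c)$ of non-negative functions on $G$, let $\sigma_T$ be the probability measure on $G^2$ proportional to $a(x)b(y)c(x+y)$. We associate with $(x,y,t)\in G^3$ the three points
$$q_1=(t-y,y),\qquad q_2=(x,t-x),\qquad q_3=(x,y)$$
and the weight
$$\Lambda_T(x,y,t)=a(x)a(t-y)b(y)b(t-x)c(x+y)c(t).$$
In this section, *split* refers to the six forms in this product. For fixed $w$, the substitution $t=w-z$ turns this into the earlier notion.

**Theorem 7.1.** *Given $r$ and $\epsilon>0$, there are $K,M,s=\mathcal E(r,1/\epsilon)$ with the following property. Let $H\ge2$, and let $T$ consist of functions $G\to[0,H]$ that are within $\gamma$ of 1 in $U^s$, where $1/\gamma$ exceeds a suitable $\mathcal E(r,1/\epsilon,H)$. Then for any $S_1,\dots,S_r\subset G^2$ there are $\tau,\tau'\in\mathcal K(H^M)$ such that $\mathbb E\tau\le2$, such that $\tau+\tau'=K\Lambda_T+o(1)$, and such that for every $i$*
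$$\mathbb E\,\tau\,1_{S_i}(q_1)1_{S_i}(q_2)1_{S_i}(q_3)\ge\sigma_T(S_i)^3-\epsilon.$$

The essential point is that $K$ does not depend on $H$.

We may assume that $\epsilon$ is small, and it is enough to prove the result with error $O(\epsilon)$. Let $R$ be as in Lemma 3.1, and let $\eta$ be a small absolute multiple of $\epsilon/R$.

Write $g\preceq g'$ if $g'-g$ is within $o(1)$ of an element of $\mathcal K(H^M)$ for some $M=\mathcal E(r,1/\epsilon)$. Such relations can be added, averaged and composed. If $g$ lies in such a class and $u$ is split, then $ug\preceq g$.

A *state* with parameters $(\rho,H',s)$ is a triple $T=(a,b,c)$ together with a *majorant* $T^*=(a^*,b^*,c)$. We require that $0\le a\le a^*$, that $0\le b\le b^*$, and that $\mathbb Ea,\mathbb Eb\ge\rho$. We also require that $a^*,b^*,c$ take values in $[0,H']$ and are within $o(1)$ of 1 in $U^s$. We shall always have $\rho\le1/2$, with $1/\rho$ and $\log_HH'$ elementary in $r$ and $1/\epsilon$.

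**Lemma 7.2.** *Given such a state, put $m=\lceil10\eta^{-2}\log(1/\eta\rho)\rceil$ and $\kappa=\eta\rho^{2m}$. If $s\ge22m^2$, then one of the following holds.*

(a) *There is $\tau\in\mathcal K(\kappa^{-2}H'^{6m^2})$ with $\tau\preceq\kappa^{-2}\Lambda_{T^*}$ and $\mathbb E\tau\le1+O(\eta)$, such that $\mathbb E\,\tau\prod_j1_{S_i}(q_j)\ge\sigma_T(S_i)^3-2\epsilon$ for every $i$.*

(b) *There is an $O(\eta)$-decomposition $\sum w_j\sigma_{T_j}$ of $\sigma_T$ with spread at least $\epsilon$ at some $S_i$. The $T_j$ are states with parameters $(\eta\kappa,H'^{m^2},s-2)$, and $\sum w_j\Lambda_{T_j^*}\preceq8\kappa^{-2}\Lambda_{T^*}$.*

**Proof.** Let $h=(h_1,\dots,h_m,k_1,\dots,k_m)$, where $h_1=k_1=0$ and the other entries are independent and uniform. Define $T_h=(a_h,b_h,c_h)$ by
$$a_h(x)=\prod_ia(x+h_i),\qquad b_h(y)=\prod_jb(y+k_j),\qquad c_h(t)=\prod_{i,j}c(t+h_i+k_j).$$
For $u\in G$, define $T_{h,u}=(a_{h,u},b_{h,u},c_h)$ by
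$$a_{h,u}(x)=a_h(x)b_h(u-x),\qquad b_{h,u}(y)=a_{h,u}(u-y).$$
Define $T_h^*$ and $T_{h,u}^*$ from $T^*$ in the same way.

Apply Lemma 3.2(ii), twice in the case of $c_h$, and then Markov's inequality. For all but a proportion $o(1)$ of the pairs $(h,u)$, the functions in $T^*_{h,u}$ are within $o(1)$ of 1 in $U^{s-2}$. Call these pairs *good*. All our weights have elementary bounds, so the other pairs contribute $o(1)$ to every average below.

Let $\alpha=(\mathbb Ea\,\mathbb Eb)^m$ and $n_h(u)=\mathbb Ea_{h,u}$. Put $\lambda_h(u)=1/(\alpha n_h(u))$ if $n_h(u)\ge\kappa$, and $\lambda_h(u)=0$ otherwise. Then $\lambda_h\le\kappa^{-2}$. Let $\pi$ be the measure on quadruples $(h,x,y,t)$ whose density with respect to uniform measure is
$$\lambda_h(t)\Lambda_{T_h}(x,y,t)=\lambda_h(t)c_h(t)\,a_{h,t}(x)b_{h,t}(y)c_h(x+y).\tag{4}$$
Let $\tau(x,y,t)$ be the average of (4) over $h$. Adding the $h_i$ to the first coordinate of $q_j$, and the $k_i$ to the second, gives a two-dimensional array $\mathbf q_j$.

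*Step 1: the laws of $\mathbf q_1$ and $\mathbf q_2$.* Consider the system of §4 with vertex weights $a,b$ and $\omega(x,y)=c(x+y)$, so that $\sigma_0=\sigma_T$. By (2), each edge weight in $t(\Gamma)$ can be replaced by 1 with error $o(1)$. Hence the system is $\eta$-consistent, by Lemma 4.2, and $\sigma_2$ has density $(1+o(1))\alpha^{-1}a_h(x)b_h(y)c_h(x+y)$.

Also by (2), $\mathbb E_yb_{h,t}(y)c_h(x+y)=n_h(t)+o(1)$. So the $(h,x,t)$-marginal of $\pi$ has density
$$\alpha^{-1}a_h(x)b_h(t-x)c_h(t)1_{n_h(t)\ge\kappa}+o(1).$$
The indicator removes mass at most $\kappa/\alpha+o(1)\le\eta+o(1)$. Thus the law of $\mathbf q_2$ is within $O(\eta)$ of $\sigma_2$. The same holds for $\mathbf q_1$, and $\pi$ has mass $1+O(\eta)$.

*Step 2: the law of $q_3$.* Let $0\le\phi\le1$, and write $\bar\phi=\phi_1+\phi_2+Z$ as in Lemma 4.1. For $j=1,2$, the arrays $\mathbf q_3$ and $\mathbf q_j$ differ only in block $j$. So Step 1 gives
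$$\int(\phi_1+\phi_2)(\mathbf q_3)\,d\pi\le\mathbb E_{\sigma_T}\phi+O(\eta).$$
The density of $\mathbf q_3$ is at most
$$\kappa^{-1}\alpha^{-1}a_h(x)b_h(y)c_h(x+y)\cdot\mathbb E_ta_h^*(t-y)b_h^*(t-x)c_h(t),$$
and the last average is $1+o(1)$ by Lemma 3.2(i). Therefore, by the choice of $m$,
$$\pi(Z(\mathbf q_3)>\eta)\le2\kappa^{-1}e^{-\eta^2m^2}+o(1)=O(\eta).$$

Now use as coordinates the entries $x_i,y_j$ of $\mathbf q_3$ and the number $d=t-x-y$. We have $n_h(t)=\mathbb E_v\prod_ia(x_i+v)\prod_jb(y_j+d-v)$, so (4) is symmetric in the $x_i$ and in the $y_j$. All points of $\mathbf q_3$ therefore have the same law, and
$$\int\phi(q_3)\,d\pi=\int\bar\phi(\mathbf q_3)\,d\pi\le\mathbb E_{\sigma_T}\phi+O(\eta).$$
This holds for every $\phi$, and so also for $1-\phi$. Hence the law of $q_3$ is within $O(\eta)$ of $\sigma_T$.

*Step 3: the majorants.* We claim that
$$\mathbb E_h\Lambda_{T_h^*}=\Lambda_{T^*}+o(1),\qquad\mathbb E_{h,u}c_h(u)\Lambda_{T^*_{h,u}}=\Lambda_{T^*}+o(1).\tag{5}$$
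In the second expression:

- $a^*$ is evaluated at $x,\ t-y,\ u-y,\ u-t+x$, each shifted by every $h_i$;
- $b^*$ is evaluated at $y,\ t-x,\ u-x,\ u-t+y$, each shifted by every $k_j$;
- $c$ is evaluated at $x+y,\ t,\ u$, each shifted by every $h_i+k_j$.

This is an admissible list of at most $11m^2$ forms. Those that involve only $x,y,t$ give exactly $\Lambda_{T^*}$, and Lemma 3.2(i) applies to the others. The first expression uses the sublist not involving $u$. This proves (5).

Since (4) is $\kappa^{-2}\Lambda_{T_h^*}$ times a split function, it follows that $\tau\preceq\kappa^{-2}\Lambda_{T^*}$.

*Step 4: the alternative.* If (a) fails, then $\pi(q_1,q_2,q_3\in S)<\theta^3-2\epsilon$ for some $S=S_i$, where $\theta=\sigma_T(S)$.

Condition on $h$ and on $t=u$, with $(h,u)$ good. Then $(x,y)$ has law $\sigma_{T_{h,u}}$. Let $V=\{v:(v,u-v)\in S\}$. The events $q_2\in S$ and $q_1\in S$ say that $x\in V$ and that $u-y\in V$. By (2) they are, up to $o(1)$, independent and equally likely. Cauchy–Schwarz and Step 1 now give $\pi(q_1,q_2\in S)\ge\theta^2-O(\eta)$. Consequently
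$$\int1_S(q_1)1_S(q_2)(1_S(q_3)-\theta)\,d\pi\le-2\epsilon+O(\eta).\tag{6}$$

Condition further on which of the two events occur. The law of $q_3$ becomes $\sigma_{T_j}$, where $T_j$ is obtained from $T_{h,u}$ by restricting its first two functions. Give $T_j$ the majorant $T^*_{h,u}$, and let $w_j$ be the $\pi$-measure of the condition.

Discard the pairs that are not good, and the triples in which a restricted function has mean less than $\eta\kappa$. As $n_h(u)\ge\kappa$, this loses weight $O(\eta)$, again by (2). By Step 2 we have an $O(\eta)$-decomposition of $\sigma_T$, and by (6) its spread at $S$ is at least $\epsilon$.

Finally, for a good pair, $a_{h,u}(x)b_{h,u}(y)c_h(x+y)$ has mean at most 2. So each of its four pieces has weight at most $2\kappa^{-2}c_h(u)$ times the uniform probability of $(h,u)$. The second part of (5) gives the last assertion of (b). $\square$

**Proof of Theorem 7.1.** Start with $T^*=T$ and $\rho=1/2$. Apply Lemma 3.1, declaring a state finished when (a) holds.

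A round replaces $L=\log(1/\rho)$ by $O(\eta^{-3}L^2)$. So over $R$ rounds all the numbers $m$, $1/\kappa$ and $\log_HH'$ are elementary in $r$ and $1/\epsilon$ alone. We may therefore start with $s=22m_0^2+2R$, where $m_0$ is the largest $m$. Each round multiplies the uniformity error by an elementary factor and takes a bounded root of it, so this error remains $o(1)$.

Let $\kappa_0$ be the smallest $\kappa$. By induction, the states created in round $i$ satisfy $\sum w_j\Lambda_{T_j^*}\preceq(8\kappa_0^{-2})^i\Lambda_T$. Let $\tau$ be the weighted sum of the functions given by (a) for the finished states. Then $\tau\preceq K\Lambda_T$ with $K=R(8\kappa_0^{-2})^R$, which provides $\tau'$.

The finished states form a $2\epsilon$-decomposition of $\sigma_T$. Hence $\mathbb E\tau\le1+O(\epsilon)$, and convexity of the cube gives the required inequalities with error $O(\epsilon)$. $\square$

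## §8. Keeping the apex out of a small set.

We now apply Theorem 7.1 in all the planes $x+y+z=w$ at once. Recall the points $p_1,p_2,p_3$ defined in (1), and put $c_0=10^{-10}$.

**Theorem 8.1.** *Given $r,\epsilon,\beta$, there are $J=\mathcal E(r,1/\epsilon)$ and $F=\mathcal E(r,1/\epsilon,1/\beta)$ with the following property. Let $C$ be a cell of size $n\ge F$ and density at least $\beta$, and let $S_1,\dots,S_r,B\subset C$. Then there is a measure $\mathbb P$ of mass at most 1 on pairs $(D,w)$, where $w\in\mathbb Z$ and $D\subset C$ is a cell of size at least $n^{1/F}$ and density at least $(\beta/2)^J$, such that if $p$ is then chosen uniformly from $D$, we have*
$$\mathbb P(p_1,p_2,p_3\in S_i)\ge c_0\mu_C(S_i)^3-\epsilon\quad\text{for all }i,\qquad\mathbb P(p\in B)\le\mu_C(B)+\epsilon.$$

**Proof.** Errors of $O(\epsilon)$ will suffice. Take $K,M,s$ from Theorem 7.1, with $s\ge12$, and put $\epsilon'=\min(10^{-5},\epsilon/K)$. Use Theorem 5.2 to decompose $\mu_C$ into cells that are $(s+1,\gamma)$-uniform and $(\epsilon',2M)$-regular for $B$. It is enough to treat one such cell, obtaining mass at most $1/2$ and the constant $10^{-9}/4$ in place of $c_0$. We can then take the weighted sum and use convexity. So assume that $C\subset[n]^3$ is such a cell.

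For $w\in G$, define $T_w=(a,b,c)$ by
$$a(x)=\nu_x(x)\nu_{y+z}(w-x),\quad b(y)=\nu_y(y)\nu_{x+z}(w-y),\quad c(t)=\nu_{x+y}(t)\nu_z(w-t).$$
Then $a(x)b(y)c(x+y)=\nu(x,y,w-x-y)$. These functions are bounded by $H=(2/\beta_C)^2$. By Lemma 3.2(ii), they are within $o(1)$ of 1 in $U^s$ for all but a proportion $o(1)$ of the $w$. For those $w$, apply Theorem 7.1 to the sets
$$S_i^w=\{(x,y):(x,y,w-x-y)\in S_i\bmod N\}.$$
Substitute $t=w-z$, and call the resulting functions $\tau_w(p)$ and $\tau'_w(p)$. For the exceptional $w$, let both be zero. Under this substitution, $q_j$ consists of the first two coordinates of $p_j$.

The function $\Lambda_{T_w}(x,y,w-z)$ equals $\nu(p)$ times six factors $\nu_\ell$, evaluated at
$$w-x,\quad w-y,\quad w-z,\quad w-x-y,\quad w-x-z,\quad w-y-z.$$
By Lemma 3.2(i), its average over $w$ is $\nu+o(1)$. Thus $g=\mathbb E_w\tau_w$ and $g'=\mathbb E_w\tau'_w$ belong to $\mathcal K(H^M)$ and satisfy $g+g'=K\nu+o(1)$. Apply regularity to $g/K\nu_0$ and $g'/K\nu_0$. With (3) and the bound $\mathbb Eg\le2$, this gives
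$$\mathbb E_{p\in G^3}1_B(p)g(p)\le2\mu_C(B)+\epsilon.\tag{7}$$

By (2), the normalizing constant of $\sigma_{T_w}$ is $1+o(1)$ for non-exceptional $w$. So the average of $\sigma_{T_w}(S_i^w)$ over these $w$ is $\mathbb E\nu1_{S_i}+o(1)$, which is at least $10^{-3}\mu_C(S_i)-o(1)$ by (3). Convexity gives
$$\mathbb E_{w,p}\tau_w(p)\prod_j1_{S_i}(p_j)\ge10^{-9}\mu_C(S_i)^3-2\epsilon.\tag{8}$$
Here the $p_j$ are computed mod $N$. However, if all three lie in $C$, then $p\in C$, since $C$ is a cylinder intersection. Moreover (1) then holds in $\mathbb Z$ when $w$ is represented in $[N]$, since points of $C$ have coordinate sums in $[3n]$.

Give $(w,p)$ the density $\tau_w(p)1_C(p)/4$. Writing $\tau_w$ as a combination of indicators of split sets $V$ expresses this measure in the required form, with $D=C\cap V$. The cells of density less than $\epsilon H^{-M}$ carry mass at most $\epsilon$, and we discard them. The two conclusions now follow from (7) and (8). $\square$

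## §9. Sets with no corners.

We can now prove the density increment. Its important feature is that $L'$ does not depend on $\beta$.

**Theorem 9.1.** *Let $0<\delta,\beta\le1$ and $L\ge1$. There are $L'\le(2L/\delta)^{O(1)}$, $J=\mathcal E(L,1/\delta)$ and $F=\mathcal E(L,1/\delta,1/\beta)$ with the following property. Let $A\subset\mathbb Z^3$ contain no corner. Let $C$ be a cell of size $n\ge F$ and density at least $\beta$, and let $W$ be a cylinder intersection with*
$$\mu_C(W)\ge e^{-L},\qquad\mu_{C\cap W}(A)\ge\delta.$$
*Then there are a cell $C'$, of size at least $n^{1/F}$ and density at least $(\beta/2)^J$, and a cylinder intersection $W'$ with*
$$\mu_{C'}(W')\ge e^{-L'},\qquad\mu_{C'\cap W'}(A)\ge\delta+\delta^4/2.$$

**Proof.** Put
$$\eta=\delta^4/1000,\qquad\rho=\eta e^{-L}/4,\qquad m=\lceil K_0\eta^{-3}\log(1/\rho)\rceil,$$
where $K_0$ is a large absolute constant.

The function $1_W(1_A-\delta+\eta)$ has mean at least $4\rho$ on $C$. Apply Theorem 5.2 with the parameters needed for Lemma 6.1 and with error at most $\rho$. On one of the resulting cells this function has mean at least $\rho$. Passing to that cell changes the size and density by permitted amounts, so we rename it $C\subset[n]^3$ and call its density $\beta$. Now Lemma 6.1 applies to $\Sigma=C\cap W$, and $\mu_\Sigma(A)\ge\delta-\eta$.

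*Step 1: a set of good arrays.* Let $a(\mathbf p)$ be the proportion of the points of an array $\mathbf p$ that lie in $A$. Apply Lemma 4.1 to $\phi=1-1_A$, and put
$$b=1-\phi_1-\phi_2-\phi_3=a+Z.$$
On $\mathcal A(\Sigma)$ we have $\mathbb Ea\ge\delta-2\eta$ and $\mathbb Eb\ge\delta-9\eta$. Hence $\mathbb E(b+\delta a^3)\ge\delta+\delta^4-15\eta$. Since $b\le8$, at least a proportion $\eta$ of these arrays satisfy $b+\delta a^3\ge\delta+3\delta^4/4$.

Divide those arrays into $O(\eta^{-4})$ classes, on each of which $a,\phi_1,\phi_2,\phi_3$ vary by at most $\eta$. Let $S$ be the largest class, and let $a_0,b_0$ be the minima of $a,b$ on it. Then
$$b_0+\delta a_0^3\ge\delta+3\delta^4/4-6\eta.\tag{9}$$
By Lemma 6.1, $S$ has density at least $\alpha$ in $\mathcal A(C)$, where $\log(1/\alpha)=O(m^2\log(1/\rho))$. By contrast, the set $B=\{\mathbf p\in\mathcal A(\Sigma):Z>\eta\}$ has density at most $e^{-\eta^2m^3}$.

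Put
$$t=\lceil\eta^{-1}\log(2/c_0\alpha^3)\rceil,\qquad\zeta=2^{-t-1}c_0\alpha^3,\qquad\epsilon=\eta\zeta.$$
Then $\log(1/\epsilon)=O(\eta^{-1}m^2\log(1/\rho))$, with a constant independent of $K_0$. So we can fix $K_0$ such that $e^{-\eta^2m^3}\le\epsilon$. This is where the gap between $m^2$ and $m^3$ is used.

*Step 2: corners made of arrays.* For $R\subset[m]^3$, let $S_R$ consist of the arrays in $S$ whose points at the positions in $R$ all lie in $A$.

Write an array as $(h,p)$, where $p$ is its first point and $h$ lists the differences between each entry and the first entry of its block. For fixed $h$, the set $C_h=\{p:(h,p)\in\mathcal A(C)\}$ is empty or a cell in $[n]^3$. Three applications of Hölder's inequality give $|\mathcal A(C)|\ge\beta^{m^3}n^{3m}$, and there are at most $(2n)^{3m-3}$ possible $h$. So the $C_h$ of density less than $\epsilon8^{-m}\beta^{m^3}$ account for at most a proportion $\epsilon$ of $\mathcal A(C)$.

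To every other $C_h$ apply Theorem 8.1, with $r=2^{m^3}$, using the sections of the sets $S_R$ and $B$. Combine the resulting measures with weights $|C_h|/|\mathcal A(C)|$. We obtain a measure $\mathbb P$ of mass at most 1 on quadruples $(h,D,w,p)$. By convexity, the arrays $\mathbf p=(h,p)$ and $\mathbf p_j=(h,p_j)$ satisfy
$$\mathbb P(\mathbf p_1,\mathbf p_2,\mathbf p_3\in S_R)\ge c_0\Big(\frac{|S_R|}{|\mathcal A(C)|}\Big)^3-2\epsilon,\qquad\mathbb P(\mathbf p\in B)\le2\epsilon.\tag{10}$$
All integrals below are with respect to $\mathbb P$.

*Step 3: many positions have their base in $A$.* Let $I$ be the indicator of the event $\mathbf p_1,\mathbf p_2,\mathbf p_3\in S$. Let $\theta$ be the proportion of positions at which all three of these arrays have a point of $A$.

If $R$ consists of $i$ independent random positions, then the expected density of $S_R$ is at least $\alpha a_0^i$. Averaging (10) gives $\int I\theta^i\ge c_0\alpha^3a_0^{3i}-2\epsilon$ for every $i\ge0$. Put $N_i=\int I(1+\theta)^i$. The binomial theorem gives
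$$N_t\ge c_0\alpha^3(1+a_0^3)^t-2^{t+1}\epsilon\ge\tfrac12c_0\alpha^3(1+a_0^3)^t.$$
By Hölder's inequality and the choice of $t$,
$$N_{t+1}/N_t\ge N_t^{1/t}\ge e^{-\eta}(1+a_0^3)\ge1+a_0^3-2\eta.$$
Thus the weight $\Psi=I\cdot((1+\theta)/2)^t$, which lies in $[0,1]$, satisfies
$$\int\Psi\ge\zeta,\qquad\int\Psi\theta\ge(a_0^3-2\eta)\int\Psi.\tag{11}$$

*Step 4: many positions have their apex in $A$.* Suppose that $I=1$. Since $\Sigma$ is a cylinder intersection, $\mathbf p\in\mathcal A(\Sigma)$. Also $\mathbf p$ differs from $\mathbf p_j$ only in block $j$, so $\phi_j(\mathbf p)=\phi_j(\mathbf p_j)$. Comparing each $\mathbf p_j$ with one fixed member of $S$ shows that $b(\mathbf p)\ge b_0-3\eta$.

Hence $a(\mathbf p)\ge b_0-4\eta$ unless $\mathbf p\in B$. Since $b_0\le8$ and $\mathbb P(\mathbf p\in B)\le2\eta\zeta$, we obtain
$$\int\Psi\,a(\mathbf p)\ge(b_0-20\eta)\int\Psi.$$
Let $\delta'=\delta+\delta^4/2$. Combining this inequality with (9) and (11) gives
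$$\int\Psi\big(a(\mathbf p)-\delta'(1-\theta)\big)\ge(\delta^4/4-28\eta)\int\Psi\ge\delta^4\zeta/8.\tag{12}$$

*Step 5: the increment.* Form a random set $R$ by $t$ independent trials, each of which adds a uniformly random position with probability $1/2$. Then $\Psi$ is the probability that $\mathbf p_1,\mathbf p_2,\mathbf p_3\in S_R$. Moreover, $a(\mathbf p)$ and $\theta$ are averages over positions. So in (12) we can fix $h,D,w,R$ and a position.

Let $v$ be the displacement from the first point of the array to that position. Put
$$Y=\{p:(h,p_j)\in S_R\text{ for }j=1,2,3\},\qquad V_j=\{p:p_j+v\in A\},$$
and let $V=V_1\cap V_2\cap V_3$. Our choice can be made so that
$$\mathbb E_{p\in D}1_Y(p)\big(1_A(p+v)-\delta'(1-1_V(p))\big)\ge\delta^4\zeta/8.$$

If $p\in V$ and $p+v\in A$, then $x+y+z=w$, since $A$ has no corner. If $D$ has size $n'$, then this plane contains at most a proportion $1/\beta_Dn'$ of $D$. For a suitable elementary $F$ this is less than $\delta^4\zeta/16$. Therefore
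$$\mathbb E_{p\in D}1_{Y\setminus V}(p)(1_A(p+v)-\delta')\ge\delta^4\zeta/16.$$

The point $p_j$ does not depend on the $j$th coordinate of $p$. So $Y\setminus V$ is the disjoint union of the three cylinder intersections
$$Y\cap V_1^c,\qquad Y\cap V_1\cap V_2^c,\qquad Y\cap V_1\cap V_2\cap V_3^c.$$
One of them, say $Y'$, contributes at least $\delta^4\zeta/48$. Take $C'=D+v$ and $W'=Y'+v$. Then $\mu_{C'\cap W'}(A)\ge\delta'$ and $\mu_{C'}(W')\ge\delta^4\zeta/48$. Finally,
$$\log(48/\delta^4\zeta)=O(\eta^{-7}\log^3(1/\rho))\le(2L/\delta)^{O(1)}.$$
The bounds for $J$ and $F$ follow from Theorems 5.2 and 8.1, because $m$, $r$ and $1/\epsilon$ are elementary in $L$ and $1/\delta$. $\square$

**Proof of Theorem 1.1.** Suppose that $A\subset[N]^3$ has density at least $\delta$ and contains no corner. Apply Theorem 9.1 repeatedly, starting with $C=[N]^3$, $W=\mathbb Z^3$ and $L=1$. Each application increases the density of $A$ by at least $\delta^4/2$, so $R=\lceil2\delta^{-4}\rceil$ applications are impossible.

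We bound the parameters of the first $R$ applications in order. First, $L_{i+1}\le(2L_i/\delta)^{O(1)}$, so all the $L_i$ are elementary in $1/\delta$. Hence all the exponents $J$ are bounded by one elementary $J_0$, and $\log(2/\beta_i)\le(J_0+1)^R$. Hence all the numbers $F$ are bounded by one elementary $F_0$. The sizes of the cells are at least $N^{F_0^{-R}}$, so all $R$ applications can be made if $N\ge F_0^{F_0^R}$. This bound is elementary in $1/\delta$, which proves the theorem with $d\ne0$.

To make $d$ positive we use Green's symmetrization, recorded in [G2]. For some $u\in[2N]^3$, the set $A\cap(u-A)$ has size at least $\delta^2N^3/8$. If it contains a corner, then it also contains the reflected corner, and one of the two has $d>0$. $\square$

**Proof of Corollary 1.2.** We may assume that $X=\{0,v_1,v_2,v_3\}$. Let $n$ be the least integer that satisfies the bound of Theorem 1.1 for density $\delta/2$, and let $\psi(x,y,z)=xv_1+yv_2+zv_3$. By increasing $K$ we may assume that $N\ge6k\Delta n/\delta$.

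Choose $u\in[N]^k$ at random. For each $p\in[n]^3$, the point $u+\psi(p)$ lies in $A$ with probability at least $\delta-3k\Delta n/N\ge\delta/2$. So for some $u$, the set $\{p\in[n]^3:u+\psi(p)\in A\}$ has density at least $\delta/2$. It contains a corner with $d>0$, and the image of that corner is a translate of $dX$ inside $A$. $\square$

## Concluding Remarks.

We have made no attempt to minimize the height of the tower.

Lemma 4.1 holds in every dimension, with the same proof and different constants. The obstacle to treating five points lies in §5. Cells would then be defined by sets of two variables, and these cannot be made uniform in the sense we need by passing to large subcubes. A set defined by the value of $g(x)y$, for a generic function $g$, illustrates the difficulty. A substitute for Lemma 5.1 that tolerates such sets would be the natural next step.
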